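\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newenvironment{pf}{\noindent\textbf{Proof:}}{\hfill$\Box$\medbreak}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbf{H}^2_{\C}}
\newcommand{\HB}{\overline{\mathbf{H}}{}^2_{\C}}
\newcommand{\PU}{\mathbf{PU}(2,1)}
\newcommand{\SU}{\mathbf{SU}(2,1)}
\newcommand{\SL}{\mathbf{SL}}

\title{Complex hyperbolic geometry of graph manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We determine which closed graph manifolds have a finite cover with a
  spherical CR uniformization. In the irreducible case, the only
  exceptions are the Euclidean and Sol manifolds. The construction
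  also gives overtwisted spherical CR structures on closed aspherical
  manifolds.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

A geometric structure that fails to exist on a $3$-manifold may well
exist on one of its finite covers. A theorem of
Kapovich~\cite{kapovich} illustrates this for conformal geometry:
every closed Haken graph manifold with non-solvable fundamental group
is finitely covered by the quotient of a domain in $S^3$ by a discrete
group of M\"obius transformations. Here and below, a \emph{graph
manifold} is a closed connected orientable $3$-manifold whose prime
summands have no hyperbolic piece in their geometric decomposition.

In this paper we solve the corresponding problem for the other rank
one geometry of $S^3$, which comes from viewing it as the boundary of
the complex hyperbolic plane $\HH$. A \emph{spherical CR structure} is
an atlas with values in $S^3$ and transition maps in $\PU$. It
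determines a contact structure, hence an orientation. If a discrete
group $\Gamma\subset\PU$ acts freely on its domain of discontinuity
$\Omega\subset S^3$, then $\Gamma\backslash\Omega$ is called the
\emph{manifold at infinity} of $\Gamma$, and we say that it admits a
\emph{spherical CR uniformization}.

Among graph manifolds, the known results concern the geometric ones
and their connected sums. Euclidean and Sol manifolds carry no
spherical CR structure, by work of Goldman~\cite{goldmanNil} and
Miner~\cite{miner}. Many Seifert manifolds do~\cite{BS,KT}, and
uniformizations of circle bundles were constructed
in~\cite{GKL,AGG}, and in~\cite{AG} for a trivial bundle. Most other
work is devoted to hyperbolic $3$-manifolds, following
Schwartz~\cite{schwartz} and the uniformization of the figure eight
knot complement by Deraux and Falbel~\cite{DF}; see~\cite{PW,acosta},
and~\cite{MX,QA} for recent families. We know of no earlier result
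that applies to general graph manifolds with non-trivial torus
decomposition.

Orientations matter in this problem. We call a closed oriented Nil
manifold \emph{positive} if it is finitely covered, preserving
orientation, by a compact quotient of the Heisenberg group
$S^3\setminus\{\infty\}$, and \emph{negative} otherwise. Exactly one of
its two orientations is positive, as one sees from the sign of the
Euler number. Our main result is the following.

\begin{thm}\label{thm:main}
  An oriented graph manifold $M$ has a finite cover with a spherical
  CR uniformization inducing the given orientation if and only if no
  prime summand of $M$ is Euclidean, Sol, or negative Nil.
\end{thm}

In particular, an irreducible graph manifold is virtually
uniformizable if and only if it is neither Euclidean nor Sol. Passing
to a cover is necessary in general (Remark~\ref{rmk:cover}). The
analogous question for manifolds with hyperbolic pieces is not settled
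here.

Theorem~\ref{thm:main} will be deduced from a statement about
arbitrary links. Let $P$ be a disjoint union of finitely many copies
of $S^3$, and let $L\subset P$ be an oriented framed link, with closed
tubular neighborhood $V$. Suppose $L$ is partitioned into non-empty
sublinks $L_1,\dots,L_r$, where $L_v$ has $b_v$ components. We write
$\Sigma_{g,b}$ for the compact oriented surface of genus $g$ with $b$
boundary circles. For $\mathbf g=(g_1,\dots,g_r)$, let
$Y(L;\mathbf g)$ be the closed oriented manifold obtained from $P$ by
replacing, for each $v$, the $b_v$ solid tori around $L_v$ by a single
copy of $\Sigma_{g_v,b_v}\times S^1$. The circles $\{x\}\times S^1$
are glued to the positive meridians, and the oriented boundary of
$\Sigma_{g_v,b_v}\times\{1\}$ to the oriented longitudes. We assume
that the result is connected.

\begin{thm}\label{thm:links}
  If all the $g_v$ are large enough, then $Y(L;\mathbf g)$ is the
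  oriented manifold at infinity of a torsion-free convex cocompact
  subgroup of $\PU$. The structure can be chosen to be the standard
  one on $P\setminus\operatorname{int}V$.
\end{thm}

The last sentence gives control of the contact structure. It has been
conjectured that the contact structure of a closed spherical CR
$3$-manifold is always tight, see Section~1 of Cheng's
survey~\cite{cheng}. This fails already for products.

\begin{thm}\label{thm:ot}
  For all large $g$, the manifold $\Sigma_{g,0}\times S^1$ carries an
  overtwisted spherical CR structure, which is a double cover of a
  uniformizable one. This CR manifold does not embed in any $\C^N$.
\end{thm}

As in~\cite{DF}, we use polyhedra bounded by bisectors. There, the
polyhedron is allowed to be invariant under a cyclic group. The
Poincar\'e polyhedron theorem gives discreteness, and the manifold at
infinity is recognized by cutting and pasting a solid torus in the
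ideal boundary. We use a loxodromic cyclic group, and we arrange the
polyhedra so that their faces are disjoint, which removes the need for
machine computation. Small copies of one four-sided polyhedron are
inserted along $L$, until each $L_v$ has become a single closed curve
that develops into a $\C$-circle. A solid torus around that curve is
then exchanged for a circle bundle. The exchange is obstructed by one
real number, which we call the twist. Complex and real Fuchsian groups
contribute to it with opposite signs, and this allows us to cancel it
for every framing and every large genus.

Several ingredients have precedents. The use of linked circles and of
covers of large genus follows Kapovich's strategy~\cite{kapovich}.
Knotted necklaces of spheres appear in~\cite{GLT}, and, for complex
hyperbolic groups with parabolics, in~\cite{DG}. Real and complex
Fuchsian groups were amalgamated in~\cite{GKL}, and our gluings are
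instances of Klein--Maskit combination~\cite{maskit}. That fillable
contact structures can have overtwisted finite covers is due to
Gompf~\cite{gompf}.

\section{Basics of complex hyperbolic geometry}

\subsection{The Siegel domain}

A general reference is~\cite{goldman}. We use the model
$$
\HH=\{(z,w)\in\C^2:\operatorname{Im}w>|z|^2\},
$$
with closure $\HB=\HH\cup S^3$ in projective space. The boundary of a
complex geodesic is called a {\bf $\C$-circle}, and it is given the
boundary orientation. Two distinct points of $S^3$ lie on a unique
$\C$-circle. We write $C_0$ for the boundary of $\{z=0\}$, that is, the
extended real $w$-axis. The stabilizer of $C_0$ consists of the maps
\begin{equation}\label{eq:stab}
(z,w)\mapsto\left(\frac{e^{i\psi}z}{m_{21}w+m_{22}},\
\frac{m_{11}w+m_{12}}{m_{21}w+m_{22}}\right),\qquad (m_{jk})\in\SL(2,\R).
\end{equation}
Taking $\psi=0$ embeds $\SL(2,\R)$ in $\PU$. The projection
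$\Pi(z,w)=w$ maps $\HB$ onto the closed upper half-plane, and the
preimage of a geodesic is a {\bf bisector}. We will often use
$$
A_{\ell,\theta}(z,w)=(e^{\ell+i\theta}z,e^{2\ell}w),\qquad
I(z,w)=(z/w,-1/w),
$$
which satisfy
\begin{equation}\label{eq:conj}
I\,A_{\ell,\theta}\,I^{-1}=A_{-\ell,\theta}.
\end{equation}
Every loxodromic element fixing $(0,0)$ and $\infty$ is one of the
$A_{\ell,\theta}$. The orbits of the rotations $A_{0,\theta}$ in $S^3$
are positive meridians of $C_0$. For $0<\alpha<\pi$, the set
$$
X_\alpha=\{(z,w)\in\HB:\ w\neq0,\infty,\ \ 0\leqslant\arg w<\alpha\}
$$
is an open neighborhood of the arc $\{z=0,\ w>0\}$, invariant under
all $A_{\ell,\theta}$. For $\ell>0$, the quotient
$X_\alpha/\langle A_{\ell,\theta}\rangle$ has an open solid torus as
its boundary.

\subsection{Generalities on Kleinian manifolds}

By a {\bf Kleinian manifold} we mean a \emph{compact} $4$-manifold with
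boundary, not necessarily connected, with an atlas of charts onto open
subsets of $\HB$ whose transition maps are locally in $\PU$. The
following standard fact is the form of the Poincar\'e polyhedron
theorem that we need.

\begin{prop}\label{prop:poincare}
  A connected Kleinian manifold $Z$ is isomorphic to
  $\Gamma\backslash(\HH\cup\Omega)$, where $\Gamma\subset\PU$ is
  torsion-free and convex cocompact, and $\Omega$ is its domain of
  discontinuity. Every non-trivial element of $\Gamma$ is loxodromic.
\end{prop}

\begin{pf}
  Cover $Z$ by finitely many compact sets, each contained in a chart.
  In the ball model, hyperbolic balls of radius $\varepsilon$ have
  Euclidean diameter $O(\varepsilon)$. So for some $\varepsilon>0$,
  every interior point of $Z$ is the center of an embedded standard
  $\varepsilon$-ball. Hence the interior of $Z$ is complete, and equal
  to $\Gamma\backslash\HH$. Non-trivial elements of $\Gamma$ move every
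  point by at least $\varepsilon$, so they are loxodromic.

  The developing map $\widetilde Z\to\HB$ is a local homeomorphism
  which is bijective on the interior, so it is injective. Its image is
  $\HH\cup\Omega'$ with $\Omega'$ open, and $\Omega'\subset\Omega$
  because the action on $\widetilde Z$ is proper. Let
  $K\subset\HH\cup\Omega'$ be a compact set meeting every orbit. Given
  $x\in\Omega$, choose $x_n\in\HH$ converging to $x$, and
  $\gamma_n\in\Gamma$ with $\gamma_nx_n\in K$. As $\Gamma$ acts
  properly on $\HH\cup\Omega$, the $\gamma_n$ take finitely many
  values. Thus $\gamma x\in K$ for some $\gamma$, and $x\in\Omega'$.
\end{pf}

\subsection{Closed chains and their twist}

A {\bf closed chain} in a Kleinian manifold $Z$ is a simple closed
curve $c\subset\partial Z$ which, in charts, is locally an arc of
$\C$-circle. It has a natural orientation. A framing of $c$ is
represented by a vector field $\nu$ along $c$, tangent to $\partial Z$
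and nowhere tangent to $c$. In a chart that takes an arc of $c$ into
the real $w$-axis, we have $dz(\nu)\neq0$. By~\eqref{eq:stab}, a change
of such charts modifies $\arg dz(\nu)$ by a locally constant function.
We may therefore define the {\bf twist} of the framed chain by
$$
\tau=\frac1{2\pi}\oint_c d\arg dz(\nu)\in\R.
$$
Adding a positive meridian to the framing adds $1$ to $\tau$, so the
twist determines the framing.

\begin{lem}\label{lem:tube}
  Let $c$ be a framed closed chain with twist $\tau$, which is not
  null-homotopic in $Z$. Then there is an $\ell>0$ such that, for all
  small $\alpha$, $c$ has a neighborhood isomorphic to
  $X_\alpha/\langle A_{\ell,2\pi\tau}\rangle$. These form a basis of
  neighborhoods of $c$, and the framing is given by the closed curves
  \begin{equation}\label{eq:longitude}
  s\mapsto A_{s\ell,2\pi\tau s}(x),\qquad 0\leqslant s\leqslant1,
  \end{equation}
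  where $x\in X_\alpha\cap S^3$ is not on $C_0$.
\end{lem}

\begin{pf}
  By Proposition~\ref{prop:poincare}, a component of the preimage of
  $c$ in $\Omega$ is an open arc of a $\C$-circle, on which a
  loxodromic element $\gamma$ acts with quotient $c$. Its endpoints are
  the fixed points of $\gamma$. We can normalize the arc to be
  $\{z=0,\ w>0\}$, and $\gamma$ to be $A_{\ell,\theta}$ with $\ell>0$.
  The natural map from $X_\alpha/\langle\gamma\rangle$ to $Z$ is defined
  for small $\alpha$. It is a local isomorphism, injective on the
  compact core curve, hence injective if $\alpha$ is small enough.
  Since the framing is $\gamma$-invariant, $\theta\equiv2\pi\tau$
  modulo $2\pi$. Finally, the curves~\eqref{eq:longitude} have twist
  $\tau$.
\end{pf}

\section{Building blocks}

\subsection{Two gluing operations}

\begin{dfn}
  A {\bf piece of type $(g,b)$} in a Kleinian manifold $Z$ consists of
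  a compact connected $3$-manifold $W\subset\partial Z$, a closed chain
  $c$ in its interior, and an identification of the exterior
  $W\setminus\operatorname{int}N(c)$ with $\Sigma_{g,b+1}\times S^1$,
  such that the circle factor is a positive meridian of $c$. The
  section $\Sigma_{g,b+1}\times\{1\}$ frames $c$, and the twist of this
  framing is the {\bf twist} of the piece. A {\bf block of genus $g$} is
  a connected Kleinian manifold whose whole boundary is a piece of type
  $(g,0)$.
\end{dfn}

\begin{lem}\label{lem:sum}
  Let $(W,c)$ and $(W',c')$ be disjoint pieces in a Kleinian manifold,
  with types $(g,b)$, $(g',b')$ and twists $\tau$, $\tau'$. By a
  modification in arbitrarily small neighborhoods of a point of $c$
  and a point of $c'$, they can be replaced by one piece of type
  $(g+g',b+b')$ and twist $\tau+\tau'+\frac12$. The product structure
  along $\partial W\cup\partial W'$ is unchanged.
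\end{lem}

We call the new piece the {\bf sum} of the two.

\medskip
\begin{pf}
  Take charts $(z,w)$ and $(z',w')$ centered at the two points, in
  which the chains are the real axes. After dilating, we may assume that
  they contain $\{|w|\leqslant2\}$ and $\{|w'|\leqslant2\}$. Remove
  $\{|w|<1\}$ and $\{|w'|<1\}$, and glue the two bounding bisectors by
  $I$. This map exchanges the two sides of $\{|w|=1\}$ and preserves the
  oriented circle $C_0$. So we get a Kleinian manifold, in which $c$
  and $c'$ are joined into one closed chain.

  The pair obtained is the connected sum of $(W,c)$ and $(W',c')$. Its
  exterior is the union of the two exteriors along a meridional
  annulus. After an isotopy, the two product structures are given near
  this annulus by the rotation orbits and by the sections $\{\arg z=0\}$
  and $\{\arg z'=0\}$. Since $I$ commutes with rotations, the fibers
  match, and the new base is the boundary connected sum of the old
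  ones.

  The map $I$ carries the first section to $\{\arg z'=-\arg w\}$. We
  isotope the second section near the annulus so that it agrees with
  this one. Then $\arg z'=0$ at $w'=-1$, and $\arg z'=-\pi$ at $w'=1$.
  As $c'$ leaves the point $w'=1$, the argument returns from $-\pi$ to
  $0$. This adds $\frac12$ to the total twist.
\end{pf}

\begin{lem}\label{lem:cap}
  Let $(W,c)$ be a piece of type $(g,b)$ and twist $\tau$ in $Z$, and
  let $Z'$ be a block of genus $k$ and twist $-\tau$. Suppose that their
  chains have neighborhoods
  $$
  X_\alpha/\langle A_{\ell,2\pi\tau}\rangle\quad\text{and}\quad
  X_{\alpha'}/\langle A_{\ell,-2\pi\tau}\rangle,\qquad\alpha+\alpha'>\pi,
  $$
  the first of which meets $\partial Z$ inside $W$. Then a modification
  in the first neighborhood gives a Kleinian manifold in whose boundary
  $W$ is replaced by $\Sigma_{g+k,b}\times S^1$. The product structure
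  along $\partial W$ is unchanged.
\end{lem}

\begin{pf}
  Choose $\beta$ with $\pi-\alpha'<\beta<\alpha$. Remove the image of
  $X_\beta$ from $Z$, and that of $X_{\pi-\beta}$ from $Z'$. The map $I$
  changes $\arg w$ into $\pi-\arg w$, and by~\eqref{eq:conj} it
  conjugates $A_{\ell,2\pi\tau}$ to $A_{\ell,-2\pi\tau}^{-1}$. So it
  identifies the two new faces, exchanging their sides, and the result
  is a Kleinian manifold. At infinity we have glued the exteriors of the
  two chains. Fibers are glued to fibers, and by~\eqref{eq:conj} the
  longitude~\eqref{eq:longitude} of $c$ is glued to the longitude of the
  block, traversed backwards. The two sections therefore join up.
\end{pf}

\subsection{Fuchsian blocks}\label{sec:fuchsian}

\begin{lem}\label{lem:cover}
  If $g,b\geqslant1$ and $n$ is odd, then $\Sigma_{g,b}$ has a connected
  cover of degree $n$ in which each boundary circle has connected
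  preimage.
\end{lem}

\begin{pf}
  Let each boundary generator act on $\Z/n$ by $x\mapsto x+1$. The
  commutator of $x\mapsto-x$ and $x\mapsto x+t$ is the translation by
  $-2t$, and this can be any translation since $n$ is odd. So the
  surface relation can be satisfied using one handle.
\end{pf}

Apply this with $n=2h-1$ to a hyperbolic one-holed torus whose geodesic
boundary has length $l/n$. We obtain a hyperbolic surface
$\Sigma(h,l)$ of genus $h$, with one geodesic boundary circle of length
$l$. The collar lemma~\cite{buser} for the one-holed torus shows that
this boundary has an embedded collar of width
\begin{equation}\label{eq:collar}
\operatorname{arcsinh}\frac{1}{\sinh\left(l/(4h-2)\right)},
\end{equation}
which increases to infinity with $h$.

\begin{prop}\label{prop:blocks}
  \begin{enumerate}
  \item Let $\ell>0$ and $\alpha'<\pi$. For all large $k$, there is a
    block of genus $k$ and twist $k-\frac12$ whose chain has a
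    neighborhood $X_{\alpha'}/\langle A_{\ell,\pi}\rangle$.
  \item For every $h\geqslant1$, there is a block of genus $h$ and twist
    $1-2h$. Its chain is not null-homotopic in the block, and it has a
    neighborhood which, up to isomorphism, does not depend on $h$.
  \end{enumerate}
\end{prop}

The opposite signs of the two twists are essential. We give the
constructions now, and postpone the calculation of the twists to the
appendix (section~\ref{sec:appendix}).

\medskip
\begin{pf}
  (1) Take a Fuchsian group with convex core $\Sigma(k,2\ell)$, and lift
  this free group to $\Gamma\subset\SL(2,\R)\subset\PU$. We arrange that
  the sector $\{\arg w<\pi/2\}$ covers the funnel. The quotient
  $\Gamma\backslash(\HH\cup\Omega)$ is compact. The map $\Pi$ exhibits
  its boundary as a circle bundle over a surface $\Sigma_{k,1}$, with the
  fibers over $\partial\Sigma_{k,1}$ collapsed to a closed chain. So this
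  is a block. Its twist is $k-\frac12$ by
  section~\ref{sec:twistC}, and hence its chain has holonomy
  $A_{\ell,\pi}$. The sector $\{\arg w<\alpha'\}$ lies within bounded
  distance of the funnel. By~\eqref{eq:collar}, for large $k$ it is
  disjoint from its images under $\Gamma\setminus\langle
  A_{\ell,\pi}\rangle$, and then so is $X_{\alpha'}$.

  (2) Consider the totally real geodesic plane
  $F=\{(x,iy):x,y\in\R,\ y>x^2\}$. The maps $A_{s,0}$ preserve $F$ and
  translate along the geodesic $\sigma=\{(0,iy):y>0\}$. Let $\Gamma$ be a
  Fuchsian group acting on $F$, with convex core $\Sigma(h,l)$ and
  boundary element $A_{1,0}$; this fixes $l$. Orthogonal projection
  extends to an equivariant map $p:\HB\to\overline F$.

  Let $U\subset\overline F$ be the union of the half-plane bounded by
  $\sigma$ on the funnel side, its open arc at infinity, and the open
  $d$-neighborhood of $\sigma$, where $d$ is the width~\eqref{eq:collar}
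  for $h=1$. For every $h$, the set
  $p^{-1}(U)/\langle A_{1,0}\rangle$ embeds in the compact manifold
  $\Gamma\backslash(\HH\cup\Omega)$. The arc $\{z=0,\ w>0\}$ projects to
  $\sigma$, so it defines a closed chain in this open set, with holonomy
  $A_{1,0}$. In section~\ref{sec:twistR} we check that this is a block
  of genus $h$ and twist $1-2h$.
\end{pf}

\section{A polyhedron with four faces}

\subsection{Side pairings}\label{sec:pairings}

Choose four disjoint closed half-disks $\Delta_1,\dots,\Delta_4$ in the
closed upper half-plane, centered on the real axis, contained in
$\{|w|<1\}$ and numbered from left to right. The sets
$B_j=\Pi^{-1}(\Delta_j)$ are half-spaces bounded by bisectors. Choose
$a_0,b_0\in\SL(2,\R)$ mapping the exterior of $\Delta_1$ to the interior
of $\Delta_3$, and the exterior of $\Delta_2$ to the interior of
$\Delta_4$, respectively.

For $(a,b)\in\PU^2$ near $(a_0,b_0)$, keep $B_1$ and $B_2$ fixed, and
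redefine $B_3$ and $B_4$ to be the closures of the complements of $aB_1$
and $bB_2$. The four half-spaces remain disjoint and contained in
$\{|w|<1\}$. Let $E(a,b)$ be the closure of their complement in $\HB$.
This polyhedron has no ridges, and pairing its faces by $a$ and $b$
gives a Kleinian manifold $Z(a,b)$. The group
$\langle a_0,b_0\rangle$ uniformizes a one-holed torus. So, as in the
proof of Proposition~\ref{prop:blocks}(1), $Z(a_0,b_0)$ is a block of
genus $1$ and twist $\frac12$.

Let $R_0$ be a $\C$-circle near $C_0$, and set
\begin{equation}\label{eq:circles}
R_3=aR_0,\quad R_2=b^{-1}R_3,\quad R_1=a^{-1}R_2,\quad R_4=bR_1.
\end{equation}
All of these are near $C_0$, so each crosses $\{|w|=1\}$ and each face of
$E(a,b)$ transversally, in two points. For $j=1,2,3$, let $G_j$ be the
arc of $R_j$ in the gap between $B_j$ and $B_{j+1}$. Let $G_0$ be the arc
of $R_0$ from $\{|w|=1\}$ to $B_1$, and $G_4$ the arc of $R_4$ from $B_4$
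to $\{|w|=1\}$. By~\eqref{eq:circles}, the side pairings join these arcs,
in the order
$$
G_0,\ G_3,\ G_2,\ G_1,\ G_4,
$$
into one embedded arc $\kappa\subset\partial Z(a,b)$, which is locally an
arc of $\C$-circle.

Write $Q$ for the part of $\partial Z(a,b)$ coming from
$\{|w|\leqslant1\}$. The compact pairs $(Q,\kappa)$ vary smoothly with
$(a,b,R_0)$, so they are all diffeomorphic to the pair for
$(a_0,b_0,C_0)$. The latter is the boundary of the block $Z(a_0,b_0)$
with its chain, minus a ball that meets the chain in an unknotted arc.

\subsection{Removing corners}

A {\bf polygon} is a simple closed curve made of finitely many positively
oriented arcs of $\C$-circles. In the next statement we allow the curve
of a piece to be a polygon.

\begin{prop}\label{prop:corners}
  Suppose that the curve of a piece of type $(g,b)$ is a polygon with
  $n$ corners. A modification in arbitrarily small neighborhoods of the
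  corners turns it into a piece of type $(g+n,b)$ whose curve is a closed
  chain. The product structure along its boundary is unchanged.
\end{prop}

\begin{pf}
  Take a chart in which a given corner is $(0,0)$ and the incoming arc
  lies on $C_0$. The outgoing arc lies on the boundary of a line
  $\{z=\mu w\}$. Composing the chart with $A_{s,0}$ replaces $\mu$ by
  $e^{-s}\mu$. So we may assume that the outgoing $\C$-circle $C'$ is as
  close to $C_0$ as we like, that the chart contains
  $\{|w|\leqslant2\}$, and that the polygon meets this set in one
  unknotted arc.

  The group $\PU$ is transitive on $\C$-circles, so $C'=fC_0$ for some
  $f$ near the identity. Put $b=fb_0$. This element is loxodromic, and the
  $\C$-circle $C''$ through its fixed points is $b$-invariant and near
  $C_0$. Write $C''=f'C_0$ with $f'$ near the identity, and put
  $a=f'a_0$. For $R_0=C_0$, the equations~\eqref{eq:circles} give
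  $$
  R_3=R_2=C'',\qquad R_1=C_0,\qquad R_4=C'.
  $$
  Now replace the half-space $\{|w|\leqslant1\}$ of the chart by the
  corresponding part of $Z(a,b)$. The arc $\kappa$ begins on $C_0$ and
  ends on $C'$, so it joins the incoming and outgoing arcs without any
  corner. By section~\ref{sec:pairings}, the topological effect is a
  connected sum of pairs with the boundary of a block of genus $1$. As in
  Lemma~\ref{lem:sum}, this raises the genus by one.
\end{pf}

\subsection{Varying the twist}

\begin{prop}\label{prop:interval}
  There is an interval $[x_0,x_1]$, with $x_0<x_1$, every point of which
  is the twist of a block of genus $1$.
\end{prop}

\begin{pf}
  The commutator $K=ba^{-1}b^{-1}a$ is loxodromic for $(a,b)$ in a small
  connected neighborhood of $(a_0,b_0)$. Take for $R_0$ the $\C$-circle
  through its fixed points. Then $R_4=KR_0=R_0$, and $\kappa$ closes up
  along $R_0\cap\{|w|\geqslant1\}$. This makes $Z(a,b)$ a block of genus
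  $1$, whose chain has holonomy conjugate to $K^{\pm1}$. Its twist is a
  continuous function of $(a,b)$, and it suffices to show that this
  function is not constant.

  Suppose it is always $\frac12$. Then $K^{\pm1}$ is conjugate to some
  $A_{\ell,\pi}$. Being a commutator, $K$ has a canonical lift to $\SU$,
  whose eigenvalues are $-e^{\ell},1,-e^{-\ell}$ up to a common cube root
  of unity. That root is $1$ at $(a_0,b_0)$, hence everywhere by
  continuity. So the trace of $K$ is real, which in $\SU$ means that
  $\operatorname{tr}K=\operatorname{tr}K^{-1}$. A non-empty open subset
  of $\SU^2$ is Zariski dense in $\SL(3,\C)^2$, so this identity holds for
  all pairs in $\SL(3,\C)$. It fails when
  $a=\operatorname{diag}(1,\omega,\omega^2)$, with $\omega=e^{2\pi i/3}$,
  and $b$ is a cyclic permutation matrix, since then $K$ is the scalar
  $\omega^{\pm1}$.
\end{pf}

\section{The manifold at infinity}\label{sec:infinity}

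We now prove Theorem~\ref{thm:links}. We start from the disjoint union of
copies of $\HB$ bounded by $P$.

\subsection{One chain for each sublink}

After an isotopy in the interior of $V$, the oriented link $L$ is smooth
and positively transverse to the contact structure~\cite{geiges}. When
two points of $L$ approach each other, the complex line through them
converges to the complex line spanned by the tangent vector. By
transversality, that line meets $S^3$ in a $\C$-circle tangent to $L$,
with the same orientation. Joining consecutive points of a fine
subdivision by short arcs of $\C$-circles therefore gives a
$C^1$-approximation of $L$. So we may assume that the components of $L$
are polygons.

Each component of $V$ is now a piece of type $(0,1)$ with polygonal
curve. We choose its product structure so that, on $\partial V$, the
section is the given longitude. Remove the corners by
Proposition~\ref{prop:corners}, then sum the $b_v$ pieces belonging to
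$L_v$ by Lemma~\ref{lem:sum}. We get a Kleinian manifold $Z$ whose
boundary is the union of $P\setminus\operatorname{int}V$ and of pieces
$(W_v,c_v)$, one for each $v$.

Choose disjoint open neighborhoods $U_v$ of the $c_v$ in $Z$, with
$U_v\cap\partial Z\subset\operatorname{int}W_v$. The remaining
modifications take place inside these sets, so we can treat each $v$
separately. Fix $v$, and let $(g',b_v)$ and $\tau'$ be the type and the
twist of $W_v$.

\subsection{Cancelling the twist}

Fix an integer $N$ with $N(x_1-x_0)\geqslant3$. As $x$ runs through
$[x_0,x_1]$, the number
$$
m=\tau'+N\left(x+\tfrac12\right)+1
$$
takes three consecutive integer values. Choose one of these, with the
corresponding $x$. Sum $W_v$ with $N$ blocks of genus $1$ and twist $x$,
and then with the block of genus $h$ from
Proposition~\ref{prop:blocks}(2). By Lemma~\ref{lem:sum}, the resulting
piece has genus $g'+N+h$ and twist
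$$
\tau=(m-1)+(1-2h)+\tfrac12=-\left(2h-m-\tfrac12\right).
$$

Its chain $c$ is not null-homotopic in the new Kleinian manifold. Indeed,
the last sum gives a free product decomposition of the fundamental group,
and the projection of $c$ to the factor of the last block is non-trivial.
By Lemma~\ref{lem:tube}, $c$ has a neighborhood
$X_\alpha/\langle A_{\ell,2\pi\tau}\rangle$, and here
$A_{\ell,2\pi\tau}=A_{\ell,\pi}$.

We claim that $\ell$ and $\alpha$ can be chosen independently of $h$.
Perform the last sum in the same way for all $h$, inside the neighborhood
given by Proposition~\ref{prop:blocks}(2). Then $c$ has a neighborhood
which does not depend on $h$. It is enough to choose $\alpha$, for $h=1$,
so small that $X_\alpha/\langle A_{\ell,\pi}\rangle$ lies in it.

Fix $\alpha'$ with $\pi-\alpha<\alpha'<\pi$, and put $k=2h-m$. For all
large $h$, Proposition~\ref{prop:blocks}(1) provides a block of genus $k$
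and twist $k-\frac12=-\tau$, whose chain has a neighborhood
$X_{\alpha'}/\langle A_{\ell,\pi}\rangle$. Lemma~\ref{lem:cap} now
replaces our piece by $\Sigma_{g_v,b_v}\times S^1$, where
$$
g_v=g'+N+h+k=g'+N+3h-m.
$$
Since $m$ takes three consecutive values and $h$ is any large integer,
$g_v$ is any large integer.

\subsection{Conclusion}

Do this for every $v$. We have never changed
$P\setminus\operatorname{int}V$, nor the product structure along
$\partial V$. So the final Kleinian manifold has oriented boundary
$Y(L;\mathbf g)$, with the standard structure on
$P\setminus\operatorname{int}V$. Each of its components has non-empty
boundary, so it is connected. Proposition~\ref{prop:poincare} finishes
the proof of Theorem~\ref{thm:links}.

\section{Finite covers of graph manifolds}

\subsection{The non-solvable case}

\begin{prop}\label{prop:graph}
  Let $M$ be an oriented irreducible graph manifold, which is either
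  non-geometric, or modeled on $\mathbf H^2\times\R$ or
  $\widetilde{\SL}(2,\R)$. Then some finite cover of $M$ is the oriented
  manifold at infinity of a torsion-free convex cocompact subgroup of
  $\PU$.
\end{prop}

\begin{pf}
  By Theorem~\ref{thm:links}, it is enough to find one link $L$ such that
  $M$ is covered by manifolds $Y(L;\mathbf g)$ with $\min g_v$ arbitrarily
  large.

  In the geometric cases, $M$ is covered by an oriented circle bundle over
  a closed surface of genus $g\geqslant2$, with some Euler number $e$. Its
  pullback to an $n$-fold cover of the base has Euler number $ne$. That
  pullback has a fiberwise $n$-fold cover, with Euler number $e$ and base
  of genus $n(g-1)+1$. All these bundles have the form $Y(L;\cdot)$, for
  one unknot $L$ whose framing is determined by $e$.

  Now let $M$ be non-geometric. By~\cite[Lemma~2.1]{KL}, it has a finite
  cover $M'$ whose Seifert components are products
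  $\Sigma_{g_v,b_v}\times S^1$ with $g_v\geqslant2$, and in which the two
  fibers on each splitting torus have intersection number $\pm1$. (The
  second property follows from the first. If the fibers meet $q$ times on
  a torus, they span a lattice of index $q$. It is induced, from either
  side, by a cover of the base that has degree $q$ on all lifts of the
  corresponding boundary circle. Suitable numbers of copies of such covers
  can be glued together.)

  Orient the fibers of each component, and thicken each splitting torus to
  $T^2\times[0,1]$. The two adjacent fibers form a basis of $H_1(T^2)$. So
  filling each end along the adjacent fiber gives an oriented $3$-sphere,
  in which the two cores form a Hopf link. Orient the cores so that the
  fibers are their positive meridians, and frame them by the boundaries of
  the sections $\Sigma_{g_v,b_v}\times\{1\}$. Let $L$ be the union of these
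  Hopf links, partitioned according to the Seifert components. By
  construction $M'=Y(L;\mathbf g)$, as oriented manifolds.

  Let $n$ be odd. Cover each component by the product of the cover from
  Lemma~\ref{lem:cover} and the $n$-fold cover of $S^1$. Each boundary torus
  then has connected preimage. In the bases given by the section and the
  fiber, the covering acts on its homology as multiplication by $n$. This
  commutes with every gluing matrix, so the covers can be glued, with the
  same matrices, into a cover of $M'$ of degree $n^2$. That cover is
  $Y(L;\mathbf g')$ for the same link $L$, where
  $$
  2-2g'_v-b_v=n(2-2g_v-b_v).
  $$
  All the $g'_v$ tend to infinity with $n$.
\end{pf}

\subsection{Proof of Theorem~\ref{thm:main}}

Suppose first that no summand of $M$ is Euclidean, Sol or negative Nil.
Then each prime summand has a uniformizable finite cover, with the correct
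orientation. For spherical manifolds we use the trivial group, for
$S^2\times S^1$ a loxodromic cyclic group, and for positive Nil manifolds a
lattice in the Heisenberg group. All remaining summands are handled by
Proposition~\ref{prop:graph}.

Oriented connected sums of uniformizable manifolds are uniformizable, by
Klein's combination theorem applied to a small spinal sphere in each domain
of discontinuity (see~\cite{BS,maskit}). Let $M_1'$ and $M_2'$ be
uniformizable covers of $M_1$ and $M_2$, of degrees $d_1$ and $d_2$. Take
$d_2$ copies of $M_1'$ and $d_1$ copies of $M_2'$, remove the preimages of a
ball in each $M_j$, and match the two sets of boundary spheres bijectively.
Any component of the result covers $M_1\#M_2$, and is a connected sum of
copies of $M'_1$, $M_2'$ and $S^2\times S^1$. So it is uniformizable, and
induction on the number of summands proves that the condition is
sufficient.

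For the converse, we observe that every connected summand $M_0$ of a
uniformizable manifold $\Gamma\backslash\Omega$ has a spherical CR structure
inducing its orientation. Indeed, the separating sphere lifts to a smoothly
embedded sphere in $\Omega\subset S^3$. This bounds a ball on each side, and
one of the two balls caps off the punctured copy of $M_0$.

If $M$ has a Euclidean, Sol or negative Nil summand, then every finite cover
of $M$ has a summand $M_0$ of the same kind. The group $\pi_1(M_0)$ is
virtually solvable. By the theorem of Goldman and
Miner~\cite{goldmanNil,miner}, a closed spherical CR $3$-manifold with
amenable holonomy is finitely covered, as a CR manifold, by $S^3$, by a Hopf
manifold $S^2\times S^1$, or by a compact quotient of the Heisenberg group.
This rules out $M_0$, and completes the proof.

\begin{rmk}\label{rmk:cover}
  Let $M$ be the connected sum of the Poincar\'e sphere and its mirror
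  image. It has a uniformizable finite cover, but it is not uniformizable
  for either orientation. Otherwise, by the observation above, both
  orientations of the Poincar\'e sphere would carry spherical CR structures.
  These would be quotients of the standard $S^3$, hence tight,
  contradicting~\cite{EH}.
\end{rmk}

\section{Overtwisted structures}

We now prove Theorem~\ref{thm:ot}. Let $U=(\text{annulus})\times[0,1]$ be a
standard solid torus in $S^3$. Let $\lambda$ be the Whitehead curve in its
interior, drawn in the annulus with exactly two crossings, which form a
clasp. We take both crossings to be negative. Then $\lambda$ is an unknot in
$S^3$, and its blackboard framing is $-2$. In the connected double cover
$\widetilde U$, each lift of $\lambda$ is null-homotopic and has a diagram
without self-crossings. It therefore bounds an embedded disk in
$\widetilde U$, and this disk induces the blackboard framing.

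Move $U$ and $\lambda$ by an ambient isotopy, so that $\lambda$ becomes a
Legendrian unknot with Thurston--Bennequin invariant $-2$. Its contact
framing is then the blackboard framing. So a lift of $\lambda$ is a
Legendrian unknot in $\widetilde U$ with invariant $0$. This violates the
bound $tb\leqslant-1$, valid for unknots in tight
manifolds~\cite{geiges}. Hence $\widetilde U$ is overtwisted.

Apply Theorem~\ref{thm:links} with $V=S^3\setminus\operatorname{int}U$, and
with $L$ the core of $V$, framed by $0$. For large $g$, we get a
uniformization of $Y(L;g)=\Sigma_{g,0}\times S^1$ which contains $U$ with its
standard structure. The circle factor is a meridian of $L$, so it generates
$\pi_1(U)$. The cover obtained by doubling this factor is again
$\Sigma_{g,0}\times S^1$. It contains $\widetilde U$, so it is overtwisted.

Finally, a closed strictly pseudoconvex CR $3$-manifold embedded in $\C^N$
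bounds a complex surface, by~\cite{HL} and resolution of singularities. It is
then tight, by the theorem of Eliashberg and Gromov (see~\cite{geiges}). So
our structure is not embeddable.

\section{Appendix - twist calculations}\label{sec:appendix}

We will use the following form of the Poincar\'e--Hopf theorem. Along the
oriented boundary of $\Sigma_{h,1}$, a nowhere vanishing vector field on the
surface makes $-\chi(\Sigma_{h,1})=2h-1$ positive turns with respect to the
tangent vector of the boundary.

\subsection{Complex Fuchsian blocks}\label{sec:twistC}

We use the notation of the proof of Proposition~\ref{prop:blocks}(1). The base
$\Sigma_{k,1}$ of the exterior of the chain is obtained by removing the image
of a sector $\{\arg w<\beta\}$. A section is a function $z=\zeta(w)$ on the
universal cover of the base, with $|\zeta|^2=\operatorname{Im}w$. It is
equivariant for~\eqref{eq:stab}, that is,
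$$
\zeta(\gamma w)=\zeta(w)/(m_{21}w+m_{22})\qquad
\text{for }\gamma=(m_{jk})\in\Gamma.
$$
Hence $\zeta^2\,\partial/\partial w$ descends to a nowhere vanishing vector
field on $\Sigma_{k,1}$. The boundary lifts to the ray $\{\arg w=\beta\}$,
whose tangent direction is constant. The surface lies to the left of this ray,
so the boundary orientation is that of increasing $|w|$, which agrees with the
orientation of the chain. Over one period, $\arg\zeta^2$ thus increases by
$2\pi(2k-1)$. The twist is $k-\frac12$.

\subsection{Real Fuchsian blocks}\label{sec:twistR}

We use the notation of the proof of Proposition~\ref{prop:blocks}(2), and we
write $J$ for the complex structure. At the point $(0,i)\in\sigma$, let $t$ be
the unit tangent vector of $\sigma$ pointing towards $\infty$, and let $n$ be
the unit vector tangent to $F$, normal to $\sigma$, and pointing into the
convex core. Let $\Theta$ be the $2$-sphere of unit vectors orthogonal to $t$.
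For $u\in\Theta$, let $x_u$ be the endpoint of the geodesic ray with direction
$u$. The map $(u,s)\mapsto A_{s,0}(x_u)$ identifies $\Theta\times\R$ with
$S^3\setminus\{(0,0),\infty\}$. The maps $A_{s,0}$ act along $\sigma$ by
parallel transport, and the arc $\{z=0,\ w>0\}$ corresponds to $u=-Jt$.

The great circle $n^\perp\subset\Theta$ is the unit normal circle of $F$. The
closed hemisphere $D$ centered at $-n$ corresponds to the points that $p$ maps
to the closed half-plane on the funnel side. So $D$ defines a solid torus in
$\Gamma\backslash\Omega$. Its complement is the unit normal bundle of the
convex core, a trivial circle bundle whose fibers are meridians of the solid
torus.

Because of the collar, a disk slightly larger than $D$ still defines an
embedded solid torus. Sliding $-Jt$ to $-n$ in this disk is an isotopy from the
chain to the core of the solid torus. So we do have a block of genus $h$. The
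isotopy preserves the framing by orbits of $A_{s,0}$, which has twist $0$. The
twist of the block is therefore the number of turns that a nowhere vanishing
normal field on the convex core makes along the boundary, with respect to
parallel transport.

It remains to find which direction in the normal plane is positive. The
positive meridian around $-Jt$ turns from $n$ to $Jn$, so we orient $t^\perp$
by the basis $(-Jt,n,Jn)$. The basis $(-n,Jn,Jt)$ has the same orientation.
Hence the positive meridian around $-n$ turns from $Jn$ to $Jt$. In other
words, $J$ maps the tangent plane of $F$, oriented by $(t,n)$, to the normal
plane \emph{reversing} orientation. For the orientation $(t,n)$, the vector $t$
gives the boundary orientation of the convex core, and it is also the direction
of the chain. A nowhere vanishing normal field has the form $J\xi$, where $\xi$
is a nowhere vanishing tangent field. Since $\xi$ makes $2h-1$ turns, $J\xi$
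makes $1-2h$ turns. The twist is $1-2h$.

\begin{thebibliography}{99}

\bibitem{acosta} M.~Acosta, Spherical CR uniformization of Dehn surgeries of the
Whitehead link complement, \emph{Geom. Topol.} 23 (2019), 2593--2664.

\bibitem{AGG} S.~Anan'in, C.~H.~Grossi and N.~Gusevskii, Complex hyperbolic
structures on disc bundles over surfaces, \emph{Int. Math. Res. Not.} (2011),
4295--4375.

\bibitem{AG} S.~Anan'in and N.~Gusevskii, Complex hyperbolic structures on disc
bundles over surfaces II. Example of a trivial bundle, preprint (2005).

\bibitem{BS} D.~Burns and S.~Shnider, Spherical hypersurfaces in complex
manifolds, \emph{Invent. Math.} 33 (1976), 223--246.

\bibitem{buser} P.~Buser, \emph{Geometry and spectra of compact Riemann
surfaces}, Birkh\"auser, 1992.

\bibitem{cheng} J.-H.~Cheng, Contact topology and CR geometry in three
dimensions, arXiv:math/0106071.

\bibitem{DF} M.~Deraux and E.~Falbel, Complex hyperbolic geometry of the figure
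eight knot, \emph{Geom. Topol.} 19 (2015), 237--293.

\bibitem{DG} F.~Dutenhefner and N.~Gusevskii, Complex hyperbolic Kleinian groups
with limit set a wild knot, \emph{Topology} 43 (2004), 677--696.

\bibitem{EH} J.~Etnyre and K.~Honda, On the nonexistence of tight contact
structures, \emph{Ann. of Math.} 153 (2001), 749--766.

\bibitem{geiges} H.~Geiges, \emph{An introduction to contact topology},
Cambridge University Press, 2008.

\bibitem{goldmanNil} W.~M.~Goldman, Conformally flat manifolds with nilpotent
holonomy and the uniformization problem for 3-manifolds, \emph{Trans. Amer.
Math. Soc.} 278 (1983), 573--583.

\bibitem{goldman} W.~M.~Goldman, \emph{Complex hyperbolic geometry}, Oxford
University Press, 1999.

\bibitem{GKL} W.~M.~Goldman, M.~Kapovich and B.~Leeb, Complex hyperbolic
manifolds homotopy equivalent to a Riemann surface, \emph{Comm. Anal. Geom.} 9
(2001), 61--95.

\bibitem{gompf} R.~Gompf, Handlebody construction of Stein surfaces, \emph{Ann.
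of Math.} 148 (1998), 619--693.

\bibitem{GLT} M.~Gromov, H.~B.~Lawson and W.~Thurston, Hyperbolic 4-manifolds
and conformally flat 3-manifolds, \emph{Publ. Math. IH\'ES} 68 (1988), 27--45.

\bibitem{HL} F.~R.~Harvey and H.~B.~Lawson, On boundaries of complex analytic
varieties I, \emph{Ann. of Math.} 102 (1975), 223--290.

\bibitem{KT} Y.~Kamishima and T.~Tsuboi, CR-structures on Seifert manifolds,
\emph{Invent. Math.} 104 (1991), 149--163.

\bibitem{kapovich} M.~Kapovich, Flat conformal structures on 3-manifolds I: the
existence problem, \emph{J. Differential Geom.} 38 (1993), 191--215.

\bibitem{KL} M.~Kapovich and B.~Leeb, 3-manifold groups and nonpositive
curvature, \emph{Geom. Funct. Anal.} 8 (1998), 841--852.

\bibitem{MX} J.~Ma and B.~Xie, Spherical CR uniformizations of a sequence of
hyperbolic 3-manifolds, arXiv:2608.11571.

\bibitem{maskit} B.~Maskit, \emph{Kleinian groups}, Springer, 1988.

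\bibitem{miner} R.~Miner, Spherical CR manifolds with amenable holonomy,
\emph{Internat. J. Math.} 1 (1990), 479--501.

\bibitem{PW} J.~R.~Parker and P.~Will, A complex hyperbolic Riley slice,
\emph{Geom. Topol.} 21 (2017), 3391--3451.

\bibitem{QA} J.~Quijas-Aceves, Spherical CR uniformization for 7 links,
arXiv:2611.30797.

\bibitem{schwartz} R.~E.~Schwartz, \emph{Spherical CR geometry and Dehn
surgery}, Annals of Mathematics Studies 165, Princeton University Press, 2007.

\end{thebibliography}

\end{document}
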